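\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Convergence of the degenerate parabolic complex Monge-Amp\`ere equation on compact Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the parabolic complex Monge-Amp\`ere equation on a compact Hermitian manifold converges for every almost everywhere positive $L^p$ density, every semipositive and big reference form, and every initial potential. The limit is unique up to a constant and the convergence is exponential on surfaces, and also in any dimension if the logarithm of the density is bounded below by a function of bounded variation. In every dimension at least three, both of these conclusions can fail for a smooth density.
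\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a compact connected Hermitian manifold of complex dimension $n$, and write $dd^c=\sqrt{-1}\partial\bar\partial$. Fix a smooth real $(1,1)$ form $\theta\ge0$, not necessarily closed, which is \emph{big}. This means that
\[
\theta+dd^c\chi\ge c\,\omega
\]
for some $c>0$ and some $\chi\le0$ with analytic singularities, smooth off its polar set. The basic example is $\theta=\omega$. Let $F$ be finite almost everywhere, with $e^F\in L^p$ for some $p>1$. We study the flow
\begin{equation}\label{flow}
\frac{\partial\varphi}{\partial t}=\log\frac{(\theta+dd^c\varphi)^n}{\omega^n}-F,\qquad \varphi(\cdot,0)=\varphi_0,
\end{equation}
where $\varphi_0$ is any $\theta$-plurisubharmonic ($\theta$-psh) function. The corresponding elliptic equation is
\begin{equation}\label{ell}
(\theta+dd^c\psi)^n=e^{F+b}\omega^n,\qquad b\in\mathbb R.
\end{equation}

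Suppose first that $\theta=\omega$ and that $F$ is smooth. Tosatti and Weinkove \cite{TW} solved \eqref{ell}, extending Yau's theorem and work of Cherrier \cite{Ch}. Gill \cite{Gi} proved that the flow starting from $\varphi_0=0$ exists for all time and, once normalized, converges smoothly to the unique solution. The K\"ahler case is due to Cao \cite{Cao}. The rate obtained by Gill is exponential, with constants that depend on higher derivatives of the data.

The existence theory has since been extended to degenerate data. After the estimates of Dinew and Ko{\l}odziej \cite{DK}, Ko{\l}odziej and Nguyen \cite{KN1} solved \eqref{ell} for $L^p$ densities. Guedj and Lu \cite{GL} allowed $\theta$ to be semipositive and big. The constant $b$ is unique. T\^o \cite{To} ran the flow from singular initial data, and Dang \cite{Da} constructed it in the present setting for bounded $\varphi_0$. We recall the meaning of \eqref{flow} in Section 2.

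Less is known about uniqueness and long time behavior. For Hermitian $\theta$, uniqueness in \eqref{ell} was proved under the hypothesis $e^F\ge c_0>0$ by Ko{\l}odziej and Nguyen \cite{KN2}, with a sharper stability estimate by Lu, Phung and T\^o \cite{LPT}. The general case has remained open (see \cite[Section 4]{LP}). In the K\"ahler setting, convergence of the weak flow on Calabi-Yau varieties was proved in \cite{EGZ,GLZ}, and Han \cite{Han} recently obtained $L^\infty$ bounds uniform in families. We know of no convergence theorem for degenerate data when $\theta$ is not closed.

Our first result needs no further hypothesis.

\begin{theorem}\label{T1}
For every $\theta$-psh function $\varphi_0$, the solution $\varphi_t$ of \eqref{flow} is bounded for large $t$, and $\varphi_t-bt$ converges uniformly on $M$ to a bounded solution $\varphi_\infty$ of \eqref{ell}. The convergence is in $C^\infty_{\rm loc}$ on any open set where $F$ and $\varphi_\infty$ are smooth.
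\end{theorem}

\begin{theorem}\label{T2}
Assume that either
\begin{itemize}
\item[(i)] $n\le2$, or
\item[(ii)] $F+b\ge h$ for some function $h$ of bounded variation.
\end{itemize}
Then the bounded solution of \eqref{ell} is unique up to a constant, and
\[
\sup_M|\varphi_t-bt-\varphi_\infty|\le Ce^{-\eta t}\qquad\text{for } t\ge T.
\]
The positive constants $C,\eta,T$ depend only on $(M,\omega,\theta,p)$, on an upper bound for $\|e^{F+b}\|_{L^p}$ and, in case (ii), on an upper bound for $\|h\|_{BV}$. They do not depend on $\varphi_0$. The local smooth convergence in Theorem \ref{T1} is also exponential.
\end{theorem}

For smooth $F$ and $\theta=\omega$ this gives the convergence statement of \cite{Gi} for all initial data, at a rate controlled by integral norms of $F$. In case (i), our proof of uniqueness also covers densities that vanish on a set of positive measure.

One would like to drop (i) and (ii). The next theorem shows that this is impossible, and it answers the uniqueness question in the negative.

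\begin{theorem}\label{T3}
Let $n\ge3$ and $M=\mathbb P^3\times Y$, where $Y$ is any compact connected complex manifold of dimension $n-3$. There are a Hermitian metric $\theta=\omega$ and a function $F$, with $b=0$, such that:
\begin{itemize}
\item[(a)] $e^F$ is smooth, vanishes to second order along two real hypersurfaces, and is positive elsewhere;
\item[(b)] equation \eqref{ell} has two smooth solutions whose difference is not constant;
\item[(c)] for some continuous $\varphi_0$ and some $c>0$, we have $\sup_M|\varphi_t-\varphi_\infty|\ge c/\log t$ for all large $t$.
\end{itemize}
\end{theorem}

Thus the dimension in (i) is optimal. Condition (ii) is sharp on the Sobolev scale: $F\in W^{1,1}$ suffices, while in the example $|\nabla F|$ is in weak $L^1$ and $F\in W^{s,1}$ for all $s<1$. We do not characterize all densities for which uniqueness holds when $n\ge3$.

Condition (ii) holds in the main geometric application. Let $V$ be a compact variety with log terminal singularities and $c_1^{BC}(V)=0$, and let $\omega_V$ be a Hermitian form on $V$. On a log resolution $\pi:M\to V$, the Chern-Ricci flow becomes \eqref{flow} with $\theta=\pi^*\omega_V$. Here $F$ is a smooth function plus $\sum a_i\log|s_i|^2$ with $a_i>-1$, so $F\in W^{1,1}$. By \cite[Theorem E]{GL}, equation \eqref{ell} has a bounded solution which is smooth on $V_{\rm reg}$ and defines a Ricci-flat metric there. Theorems \ref{T1} and \ref{T2} give the following.

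\begin{corollary}
This Ricci-flat potential is the only bounded solution of \eqref{ell}, up to a constant. The weak Chern-Ricci flow from any current $\omega_V+dd^c\varphi_0\ge0$ converges exponentially fast to the Ricci-flat metric, uniformly at the level of potentials and in $C^\infty_{\rm loc}(V_{\rm reg})$.
\end{corollary}

We next describe the proof and the earlier ideas that it uses. The argument of \cite{Gi} goes through a Li-Yau Harnack inequality. That requires uniform parabolicity, which is not available here. We work with smooth approximations, relying on \cite{Ch,TW,Gi} for their existence, and we never estimate second derivatives globally.

In Section 2 we bound $\varphi$ and show that $|\partial_t\varphi|\le Ct^{-1/2}$. We use Ko{\l}odziej's perturbation method \cite{Ko} and an initial barrier of the kind used in \cite{DL}. These estimates suffice for Theorem \ref{T1}.

Section 3 proves a measure estimate for supersolutions of the linearized flow. It combines the use of the Aleksandrov-Bakelman-Pucci principle on manifolds, due to B{\l}ocki \cite{Bl} and Sz\'ekelyhidi \cite{Sz}, with the parabolic contact set of Tso \cite{Ts}.

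In Section 4 we prove a Lipschitz stability estimate. For Hermitian $\theta$ and $e^F\ge c_0$ it is in \cite{LPT}, and K\"ahler analogues of the underlying linear estimate are in \cite{GPSS}. On surfaces we use the mechanism behind Buchdahl's Hodge index inequality \cite{Bu}, together with an auxiliary Monge-Amp\`ere equation in the spirit of Chiose \cite{Chi}.

Section 5 turns stability into exponential decay. The linearized operator is not self-adjoint, so we must exclude almost periodic behavior in time. We do this by repeated averaging, an argument related to the zero-two law of Ornstein and Sucheston \cite{OS}.

We pass to the limit in Section 6 and construct the example in Section 7.

\section{Preliminary estimates}

We write $\theta_u=\theta+dd^cu$, and similarly for other forms. We use the following known results.

\medskip\noindent
\textbf{(A)} \cite{Ch,TW,Gi}. Let $\alpha$ be a Hermitian metric and let $g>0$ be smooth. For $\lambda>0$, the equation $\alpha_u^n=e^{\lambda u}g\,\omega^n$ has a unique smooth solution with $\alpha_u>0$. For $\lambda=0$ the same holds after multiplying $g$ by a unique constant, and $u$ is unique up to a constant. The flow \eqref{flow} has a smooth solution for all time if $\theta=\alpha$, $F$ and $\varphi_0$ are smooth, and $\alpha_{\varphi_0}>0$.

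\medskip\noindent
\textbf{(B)} \cite[Theorem B and Section 1.2]{GL}. Let $0\le g\in L^q$, where $q>1$ and $\int g\,\omega^n>0$. There is a unique $c>0$ for which $\theta_u^n=cg\,\omega^n$ has a bounded $\theta$-psh solution. For $\lambda>0$, the equation $\theta_u^n=e^{\lambda u}g\,\omega^n$ has a unique bounded $\theta$-psh solution. If $u,v$ are bounded and $\theta$-psh, and $\theta_u^n\le c\,\theta_v^n$ on $\{u<v\}$ for some $c<1$, then $u\ge v$. In particular $e^{-v}\theta_v^n\ge e^{-u}\theta_u^n$ implies $v\le u$.

\medskip\noindent
\textbf{(C)} \cite[Theorems A, B, C]{Da}. For bounded $\varphi_0$, the flow \eqref{flow} has a unique \emph{pluripotential solution}. This is a family of bounded $\theta$-psh functions $\varphi_t$, locally uniformly Lipschitz and semiconcave in $t>0$ and continuous on $\{\chi>-\infty\}\times(0,\infty)$, such that $\varphi_t\to\varphi_0$ in $L^1$ as $t\to0$ and
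\[
dt\wedge\theta_{\varphi_t}^n=e^{\partial_t\varphi+F}\,dt\wedge\omega^n .
\]
A bounded subsolution with this continuity stays below a bounded semiconcave supersolution if it does so initially. Finally, suppose that we approximate $\theta$ by Hermitian forms $\ge\theta$, the density $e^F$ in $L^p$, and $\varphi_0$ boundedly in $L^1$. Then the solutions converge locally uniformly on $\{\chi>-\infty\}\times(0,\infty)$.

\medskip
For unbounded $\varphi_0$, the solution of \eqref{flow} means the decreasing limit of the solutions starting from $\max(\varphi_0,-k)$.

In Sections 2--6 we assume, as we may, that $\int_M\omega^n=1$. Volumes $|E|$ and norms $\|\cdot\|_p$ refer to $\omega^n$, or to $\omega^n\,dt$ in space-time. In Sections 2--5 all data are smooth. We let $\alpha=\theta+j^{-1}\omega$ for some $j\ge1$, and set
\[
\cH=\{u\in C^\infty(M):\alpha_u>0\},\qquad \MA(u)=\alpha_u^n/\omega^n,\qquad \Delta_uv=\tr_{\alpha_u}dd^cv .
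\]
We fix a smooth $f=e^F$ with $\|f\|_p\le K$. We assume that $\MA(\psi)=f$ for some $\psi\in\cH$ with $\sup\psi=0$. A constant is \emph{uniform} if it depends only on $(M,\omega,\theta,p)$ and on the bounds called $K$; in particular it does not depend on $j$. The letters $C,c,\kappa$ denote positive uniform constants, which may change from line to line.

The arithmetic-geometric mean inequality gives, for $u,v\in\cH$,
\begin{equation}\label{amgm}
\Delta_u(v-u)+n=\tr_{\alpha_u}\alpha_v\ge n\Big(\frac{\MA(v)}{\MA(u)}\Big)^{1/n}\ge n+\log\frac{\MA(v)}{\MA(u)}.
\end{equation}
By Gauduchon's theorem \cite{Ga}, some positive multiple of $\omega^{n-1}$ is $dd^c$-closed. Hence for every Hermitian metric $\Omega$ and every $u$ with $\Omega_u\ge0$,
\begin{equation}\label{mass}
\int\Omega_u\wedge\omega^{n-1}\le C\int\Omega\wedge\omega^{n-1}.
\end{equation}
Put $q=(p+1)/2$ and $\beta=1/q-1/p>0$. We begin with a smooth version of the barriers of \cite{GL}.

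\begin{lemma}\label{barrier}
Let $g\ge0$ be bounded and upper semicontinuous, with $\|g\|_q\le1$. There is $w\in\cH$ with $-1\le w\le0$ and $\MA(w)\ge cg$.

Consequently, if $g\ge0$ is continuous with $\|g\|_p\le K$, and $E$ is compact with $|E|\le\mu$ for some $\mu>0$, then there is such a $w$ with $\MA(w)\ge c\mu^{-\beta}g$ on $E$.
\end{lemma}

\begin{proof}
Enlarging $g$, we may assume that it is smooth, $g\ge1$ and $\|g\|_q\le3$. We claim that there is a uniform $m>0$ such that every such $g$ admits a $\theta$-psh function $v$ with $-1\le v\le0$ and $\theta_v^n\ge mg\,\omega^n$. If not, choose $g_k$ for which $m=4^{-k}$ fails. Solve the first equation in (B) for $\sum2^{-k}g_k$, and scale the solution to have oscillation at most one. This gives a contradiction for large $k$.

Now solve $\MA(w)=e^wg$. At a maximum point of $w$ we see that $w\le C$. By (B), applied to $\alpha$, we have $w\ge v+\log m$. So $(w-\sup w)/C$ has the required properties. The last statement follows from $\|g1_E\|_q\le K\mu^\beta$.
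\end{proof}

\begin{lemma}\label{L1}
Let $u\in\cH$ with $\|\MA(u)\|_p\le K$. Then $\osc u\le C$. If also $v\in\cH$ and $|u|,|v|\le K$, then
\[
\sup(v-u)\le C\|v-u\|_1^\gamma,\qquad \gamma=\beta/2n .
\]
\end{lemma}

\begin{proof}
Let $v\in\cH$ with $|v|\le K$ and $v\ne u$. For $s>0$, the set $E=\{v-u\ge s\}$ has volume at most $\mu=\|v-u\|_1/s$. Take $w$ with $\MA(w)\ge c\mu^{-\beta}\MA(u)$ on $E$, and let $\eps=(2\mu^\beta/c)^{1/n}$. Suppose that $\eps\le1$. At a maximum point of $(1-\eps)v+\eps w-u$ we have $\MA(u)\ge\eps^n\MA(w)$, so this point is not in $E$. Hence
\[
\sup(v-u)\le s+(2K+1)\eps .
\]
For the first claim, take $v=0$ and $\sup u=0$. Then $\|u\|_1\le C$, so $\eps\le1$ for a large uniform $s$. For the second, take $s=\|v-u\|_1^{1/2}$. If this gives $\eps>1$, then $\|v-u\|_1\ge c$ and the claim is trivial.
\end{proof}

\begin{theorem}\label{basic}
Let $\varphi$ solve $\partial_t\varphi=\log\MA(\varphi)-F$, with $\varphi_0\in\cH$ and $\sup\varphi_0=0$. There is a uniform $T_1$ such that for $t\ge T_1$,
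\[
|\varphi_t|\le C,\qquad |\partial_t\varphi|\le Ct^{-1/2}.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{L1}, $|\psi|\le C$. Comparison with the stationary solutions $\psi+\text{const}$ gives $\varphi\le C$.

By the uniform Skoda theorem \cite[Theorem 8.11]{GZ}, there is a uniform $a>0$ with $\|e^{-a\varphi_0}f\|_q\le C$. Take $w\in\cH$ with $-1\le w\le0$ and $\MA(w)\ge ce^{-a\varphi_0}f$. For $0\le t\le T_0=1/a$, set
\[
\underline\varphi=(1-at)\varphi_0+atw+\int_0^t\log\big(c(as)^n\big)\,ds .
\]
Then
\[
\log\MA(\underline\varphi)-F\ge\log\big(c(at)^n\big)-a\varphi_0\ge\partial_t\underline\varphi .
\]
So $\varphi\ge\underline\varphi$, and $\varphi_{T_0}\ge-C$. Comparing with $\psi$ again, we get $|\varphi_t|\le C$ for $t\ge T_0$.

Next we recall the standard semiconcavity estimate. Dots denote time derivatives. We have $\ddot\varphi=\Delta_\varphi\dot\varphi$ and
\[
(\partial_t-\Delta_\varphi)\ddot\varphi=-|dd^c\dot\varphi|^2_{\alpha_\varphi}\le-\ddot\varphi^2/n .
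\]
Therefore $\ddot\varphi\le n/t$. Let $t\ge T_1=2T_0+4$ and $s=\sqrt t\le t/2$. Taylor's formula gives $\varphi_{t\pm s}\le\varphi_t\pm s\dot\varphi_t+n$. Hence $s|\dot\varphi_t|\le C$.
\end{proof}

\section{The measure estimate}

The following estimate takes the place of the Harnack inequality. It requires no ellipticity bounds.

\begin{theorem}\label{measure}
Let $u_t\in\cH$, $0\le t\le1$, be a smooth path with $|u|+|\partial_tu|\le K$ and $\MA(u_t)\le Kf$. Put $\cL=\partial_t-\Delta_{u_t}$. Suppose that $v$ is smooth on $M\times[0,1]$, and that
\[
v\ge0,\qquad \cL v\ge0,\qquad \min_Mv(\cdot,1)\le1 .
\]
Then the set $\{v\le C,\ \cL v\le C\}$ has measure at least $\kappa$.
\end{theorem}

\begin{proof}
Set $A=2K+3$ and $C_1=K+n+A$. The compact set
\[
B_N=\{f\ge N\}\cup\{\chi\le-N\}
\]
has volume tending uniformly to zero as $N\to\infty$. By Lemma \ref{barrier} and \eqref{amgm}, we can fix a uniform $N$ and $w\in\cH$ with $-1\le w\le0$ such that
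\begin{equation}\label{bad}
\tr_{\alpha_u}\alpha_w>2C_1\quad\text{on } B_N\times[0,1].
\end{equation}
Let $\Psi$ be a smooth, convex, nondecreasing function with $\Psi\ge-N-2$, which is constant near $-\infty$ and satisfies $\Psi(s)=s$ for $s\ge-N-1$. Put $\chi_N=\Psi(\chi)/(N+2)$. This function is smooth, $-1\le\chi_N\le0$ and $\alpha_{\chi_N}\ge0$. Moreover $\alpha_{\chi_N}\ge c\,\omega$ on $\{\chi\ge-N-1\}$.

Define
\[
G=v+u-\tfrac12(w+\chi_N)+A(1-t).
\]
Then
\begin{equation}\label{LG}
\cL G\ge\cL v-C_1+\tfrac12\tr_{\alpha_u}\alpha_w+\tfrac12\tr_{\alpha_u}\alpha_{\chi_N}.
\end{equation}
We have $\min G(\cdot,1)\le K+2$ and $G(\cdot,0)\ge K+3$. So $G$ attains its minimum at a point $(x_1,t_1)$ with $t_1>0$. There $\cL G\le0$, so $x_1\notin B_N$ by \eqref{bad} and \eqref{LG}.

Choose a coordinate ball $B=\{|z|<r\}\subset\{\chi>-N-1\}$ centered at $x_1$. We can take $r$ uniform, with $\omega$ uniformly equivalent to the Euclidean metric on $B$. Fix a uniform $\tau>0$ such that $\tau r^2\le1$ and $\tau\,dd^c|z|^2\le\frac12\alpha_{\chi_N}$ on $B$. Let
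\[
H=G-G(x_1,t_1)+\tau|z|^2 .
\]
Then $H(x_1,t_1)=0$, and $H\ge\tau r^2$ on the parabolic boundary of $B\times[0,t_1]$. Let $\Gamma\subset B\times[0,t_1]$ be the set where
\[
H\le\tau r^2,\qquad \partial_tH\le0,\qquad D^2H\ge0 .
\]
Here $D^2H$ is the real Hessian in $z$.

Consider an affine function $a+\xi\cdot z$ with $\xi\in\mathbb R^{2n}$, $|\xi|<\tau r/8$ and $\tau r^2/4<a<\tau r^2/2$. It lies below $H$ on the parabolic boundary and above $H$ at $(x_1,t_1)$. At the first time that it touches $H$, the contact point is in $\Gamma$. Thus the image of $\Gamma$ under $(z,t)\mapsto(DH,\,H-z\cdot DH)$ contains all these pairs $(\xi,a)$. By the area formula,
\begin{equation}\label{abp}
c\le\int_\Gamma|\partial_tH|\det D^2H .
\end{equation}

On $\Gamma$, inequality \eqref{LG} and the choice of $\tau$ give
\[
|\partial_tH|+\Delta_uH+\cL v+\tfrac12\tr_{\alpha_u}\alpha_w\le C_1 .
\]
All four terms are nonnegative. Hence $\cL v\le C_1$ on $\Gamma$, and $\Gamma$ avoids $B_N\times[0,1]$, so that $\MA(u)\le KN$ there. Since $D^2H\ge0$, we get (see \cite{Bl} for the first inequality)
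\[
\det D^2H\le C(\det H_{i\bar k})^2\le C\big(\MA(u)(\Delta_uH)^n\big)^2\le C .
\]
So \eqref{abp} yields $|\Gamma|\ge\kappa$. Finally $G\le K+3$ on $\Gamma$, and hence $v\le2K+3$ there.
\end{proof}

\section{The stability estimate}

In Sections 4 and 5 we assume that
\begin{equation}\label{hyp}
n\le2,\qquad\text{or}\qquad F\ge h\ \text{ for a smooth $h$ with }\|h\|_{W^{1,1}}\le K .
\end{equation}
We first record a weak Poincar\'e inequality.

\begin{lemma}\label{poincare}
Let $\sigma$ be a Hermitian metric with $\int\sigma\wedge\omega^{n-1}\le K$ and $\sigma^n\ge e^h\omega^n$, where $h$ is smooth and $\|h\|_{W^{1,1}}\le K$. Let $\ell$ be smooth with $|\ell|\le1$. Suppose that for some $a$, both $\{\ell\le a\}$ and $\{\ell\ge a+\frac14\}$ have volume at least $\kappa$. Then
\[
\int|\partial\ell|^2_\sigma\,\sigma^n\ge c .
\]
\end{lemma}

\begin{proof}
Call the integral $\mathcal E$. Let $\zeta=\min\{1,\max(0,1+h/N)\}$, so that $\|1-\zeta\|_{W^{1,1}}\le K/N$. We have $|\partial\ell|_\omega^2\le|\partial\ell|^2_\sigma\tr_\omega\sigma$, and $\omega^n\le e^N\sigma^n$ where $\zeta\neq0$. By Cauchy-Schwarz,
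\[
\|\nabla(\zeta\ell)\|_1\le K/N+Ce^{N/2}\mathcal E^{1/2}.
\]
The $L^1$ Poincar\'e inequality for $\omega$ then provides a constant $a'$ with
\[
\|\ell-a'\|_1\le C/N+Ce^{N/2}\mathcal E^{1/2}.
\]
The left side is at least $\kappa/8$. Choosing $N$ large finishes the proof.
\end{proof}

\begin{theorem}\label{linear}
Let $u\in\cH$ with $|\log\MA(u)-F|\le K$. Then every smooth function $v$ satisfies
\[
\osc v\le C\sup|\Delta_uv| .
\]
\end{theorem}

\begin{proof}
Normalize $\sup u=0$, so that $|u|\le C$. We may assume that $\min v=0$ and $\max v=1$. Let $\eps=\sup|\Delta_uv|$, which is positive by the strong maximum principle. We show that $\eps$ cannot be smaller than a uniform constant.

Apply Theorem \ref{measure}, with the constant path $u$, to $t+v/\eps$ and to $t+(1-v)/\eps$. This gives
\begin{equation}\label{two}
|\{v\le C\eps\}|\ge\kappa,\qquad |\{v\ge1-C\eps\}|\ge\kappa .
\end{equation}
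In each of the three cases below we contradict Lemma \ref{poincare} for small $\eps$.

\medskip\noindent
\emph{The case $F\ge h$.} Let $\Lambda=\log(1/\eps)$ and $\ell=\Lambda^{-1}\log(v+\eps)$. For small $\eps$ we have $|\ell|\le1$. Also $\ell\le-\frac12$ on the first set in \eqref{two}, and $\ell\ge-\frac14$ on the second. Since $\Delta_uv\le v+\eps$,
\[
\Lambda^2|\partial\ell|^2_{\alpha_u}\le1-\Lambda\Delta_u\ell .
\]
Now $\int(\Delta_u\ell)\,\alpha_u^n=n\int\ell\,dd^c(\alpha_u^{n-1})$. Because $d\alpha_u=d\alpha$ is bounded in $C^1$,
\[
|dd^c(\alpha_u^{n-1})|\le C\big(\omega^2\wedge\alpha_u^{n-2}+\omega^3\wedge\alpha_u^{n-3}\big),
\]
where terms with negative exponents are omitted. The right side has bounded integral by the Chern-Levine-Nirenberg inequality, since $|u|\le C$. Therefore $\int|\partial\ell|^2_{\alpha_u}\alpha_u^n\le C/\Lambda$. This contradicts Lemma \ref{poincare} with $\sigma=\alpha_u$.

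\medskip\noindent
\emph{The case $n=1$.} Here $\int|\partial v|_\omega^2\,\omega=-\int v\,dd^cv\le C\eps$, and we take $\sigma=\omega$ and $\ell=v$.

\medskip\noindent
\emph{The case $n=2$.} Let $\Omega$ be the Gauduchon metric conformal to $\alpha_u$, so $dd^c\Omega=0$. Scale it so that $\nu=\Omega\wedge\alpha_u$ is a probability measure. Then $\int\Omega\wedge\alpha_w=1$ for every integrable $w$. Taking $w=\chi$ gives $\int\Omega\wedge\omega\le C$.

We claim that $\Omega$ is nondegenerate on a set of definite size. For $w\in\cH$ we have $\Omega\wedge\alpha_w\ge(\MA(w)/\MA(u))^{1/2}\nu$. So Lemma \ref{barrier} gives $\nu(E)\le C|E|^{\beta/2}$ for every compact $E$. On the other hand,
\[
\nu=(\Omega^2/\omega^2)^{1/2}\MA(u)^{1/2}\,\omega^2 .
\]
Hence, for a small uniform $c_1$, the set $E=\{\Omega^2\ge c_1\omega^2\}$ has $\nu(E)\ge\frac12$. It follows that $|E|\ge c_2$, which proves the claim.

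For $\tau>0$, use (A) to solve
\[
(\Omega+dd^c\phi)^2=e^\phi(\Omega^2+\tau\omega^2),\qquad \Omega_\phi>0 .
\]
The maximum principle gives $\phi\le0$. Since $dd^c\Omega=0$ and $n=2$, we have $\int\Omega_\phi^2=\int\Omega^2$. Thus
\[
\int(1-e^\phi)\,\Omega^2=\tau\int e^\phi\omega^2\le\tau .
\]
We can therefore fix a uniform $\tau$ for which $|E\cap\{\phi\ge-1\}|\ge c_2/2$. By \eqref{mass}, $\|\tr_\omega dd^c\phi\|_1\le C$. The $L^1$ estimate for this fixed elliptic operator gives $\|\phi-\int\phi\,\omega^2\|_{W^{1,1}}\le C$. As $-1\le\phi\le0$ on a set of volume at least $c_2/2$, we conclude that $\|\phi\|_{W^{1,1}}\le C$.

The metric $\sigma=e^\phi\Omega_\phi$ satisfies $\sigma^2\ge\tau e^{3\phi}\omega^2$ and $\int\sigma\wedge\omega\le C$, so Lemma \ref{poincare} applies to it. Since $\phi\le0$, we also have $\sigma\le\Omega+dd^ce^\phi$.

Let $S=\sqrt{-1}\partial v\wedge\bar\partial v=\frac12dd^c(v^2)-v\,dd^cv$. Then $dd^cS=-(dd^cv)^2$, and so
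\[
\int S\wedge\sigma\le\int S\wedge\Omega+\int S\wedge dd^ce^\phi=-\int v\,dd^cv\wedge\Omega-\int e^\phi(dd^cv)^2 .
\]
The first term on the right equals $-\frac12\int v\,\Delta_uv\,d\nu\le\eps/2$. For the second, comparing the product and the sum of the two eigenvalues of $dd^cv$ gives $(dd^cv)^2\le\frac14\eps^2\alpha_u^2$. Since $\int(dd^cv)^2=0$, this implies $\int|(dd^cv)^2|\le C\eps^2$. Thus $\int|\partial v|_\sigma^2\,\sigma^2\le C\eps$, which contradicts Lemma \ref{poincare} with $\ell=v$.
\end{proof}

\begin{theorem}\label{stab}
Let $u,v\in\cH$ with $|\log\MA(u)-F|\le K$ and $|\log\MA(v)-F|\le K$. Then
\[
\osc(v-u)\le C\sup\Big|\log\frac{\MA(v)}{\MA(u)}\Big| .
\]
\end{theorem}

\begin{proof}
Let $g=\log(\MA(v)/\MA(u))$. For $0\le s\le1$, solve
\[
\log\MA(u_s)=\log\MA(u)+sg+a_s,\qquad \int u_s\,\omega^n=0,\qquad a_s\in\mathbb R .
\]
By (A) and the implicit function theorem, $(u_s,a_s)$ is smooth in $s$. Also $a_0=0$, and $u_0,u_1$ agree with $u,v$ up to constants. Differentiating gives $\Delta_{u_s}\partial_su_s=g+a_s'$. The maximum principle shows that $|a_s'|\le\sup|g|\le2K$. Theorem \ref{linear} now gives $\osc\partial_su_s\le C\sup|g|$, and we integrate in $s$.
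\end{proof}

\section{Decay of the oscillation}

We first show that if a supersolution is very small at a late time, then its average over a long time interval is small at some point.

\begin{lemma}\label{average}
Given $L\ge1$ and $\lambda>0$, there are $m\in\mathbb N$ and $\eps>0$, depending only on $L$, $\lambda$ and uniform constants, with the following property. Suppose that $v$ is smooth on $M\times[0,\infty)$, and that
\[
0\le v\le1,\qquad (\partial_t-\Delta_\psi)v\ge0,\qquad \min_Mv(\cdot,m)\le\eps .
\]
Then
\[
\min_M\frac1L\int_0^Lv(\cdot,t)\,dt\le\lambda .
\]
\end{lemma}

\begin{proof}
The operator does not depend on $t$, so averages of time translates of $v$ are again supersolutions. We construct probability densities $\nu_1,\dots,\nu_m$ on $[0,1]$, each bounded by $1/\kappa$, such that $\mu_k=\nu_1*\dots*\nu_k$ and $v_k(x,t)=\int v(x,t+s)\mu_k(s)\,ds$ satisfy
\begin{equation}\label{ind}
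\min_Mv_k(\cdot,m-k)\le C^k\eps .
\end{equation}
Start with $v_0=v$. Given \eqref{ind} for some $k<m$, apply Theorem \ref{measure} to $v_k/(C^k\eps)$ on $[m-k-1,m-k]$. By Fubini's theorem, there are a point $y\in M$ and a set $S\subset[0,1]$ of measure at least $\kappa$ such that $v_k(y,m-k-1+s)\le C^{k+1}\eps$ for $s\in S$. Take $\nu_{k+1}=1_S/|S|$. This completes the induction. In particular, for some $y$,
\begin{equation}\label{small}
\int v(y,s)\mu_m(s)\,ds\le C^m\eps .
\end{equation}

Let $\phi=L^{-1}1_{[0,L]}$. We show that $\mu_m*\phi$ is close to $\mu_m$ in $L^1$. We have
\[
1-|\hat\nu_k(\xi)|^2=\iint\big(1-\cos\xi(s-s')\big)\nu_k(s)\nu_k(s')\,ds\,ds'\ge c\min(1,\xi^2).
\]
Indeed, for fixed $s'$, the set of $s\in[0,1]$ for which $\xi(s-s')$ is within $\kappa\min(1,|\xi|)/10$ of $2\pi\mathbb Z$ has measure at most $\kappa/2$. Also $|1-\hat\phi(\xi)|\le\min(2,L|\xi|)$ and $\|\nu_1\|_2^2\le1/\kappa$. Apply Plancherel's theorem, treating $|\xi|\le1$ and $|\xi|\ge1$ separately:
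\[
\|\mu_m*\phi-\mu_m\|_2^2\le CL^2m^{-3/2}+Ce^{-cm}.
\]
Both densities are supported in $[0,m+L]$. By Cauchy-Schwarz, we can fix $m$ so large that $\|\mu_m*\phi-\mu_m\|_1\le\lambda/2$. Then take $\eps=\lambda/(2C^m)$.

Put $V(x,s)=L^{-1}\int_s^{s+L}v(x,t)\,dt$. By \eqref{small}, $\int V(y,s)\mu_m(s)\,ds\le\lambda$. So $V(y,s)\le\lambda$ for some $s\ge0$. Since $V$ is a supersolution, $\min_MV(\cdot,s)$ is nondecreasing in $s$, and the lemma follows.
\end{proof}

\begin{theorem}\label{decay}
Assume \eqref{hyp}, and let $\varphi$ be as in Theorem \ref{basic}. There is a uniform $\eta>0$ such that
\[
\sup_M|\varphi_s-\varphi_t|\le Ce^{-\eta t}\qquad\text{for } s\ge t\ge T_1 .
\]
\end{theorem}

\begin{proof}
Let $\rho=\varphi-\psi$. By the maximum principle, $\max\rho_t$ is nonincreasing and $\min\rho_t$ is nondecreasing. So it suffices to show that $\osc\rho_t$ drops by a uniform factor over a time interval of uniform length starting at any $t\ge T_1$.

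Translate the starting time to $0$, so that $|\varphi|+|\partial_t\varphi|\le C$ for all $t\ge0$. Add a constant to $\psi$ so that $\min\rho_0=0$. Let $\delta=\max\rho_0\le C$; we may assume that $\delta>0$. Then $0\le\rho\le\delta$.

Let $L$ be a large integer, to be fixed below, and put
\[
\lambda=L^{-1/2},\qquad \bar\rho=\frac1L\int_0^L\rho_t\,dt .
\]
The constants $C$ and $\kappa$ in what follows do not depend on $L$. By \eqref{amgm}, $(\partial_t-\Delta_\psi)\rho\le0$. Lemma \ref{average}, applied to $1-\rho/\delta$, shows that either $\max\rho_m\le(1-\eps)\delta$ or
\begin{equation}\label{alt}
\max\bar\rho\ge(1-\lambda)\delta .
\end{equation}
In the first case we are done. We will show that \eqref{alt} implies $\min\rho_L\ge\lambda\delta$, which completes the proof.

\medskip\noindent
\emph{Step 1. An elliptic barrier.} By the concavity of $\log\det$,
\[
\log\MA(\psi+\bar\rho)-F\ge\frac{\rho_L-\rho_0}{L}\ge-\lambda^2\delta .
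\]
Use (A) to solve
\[
\log\MA(\psi+w)-F=\lambda(w-\bar\rho),\qquad \psi+w\in\cH .
\]
The maximum principle at the extrema of $w$ gives $0\le w\le\delta$. At a minimum point of $w-\bar\rho$ it gives $w\ge\bar\rho-\lambda\delta$. By Theorem \ref{stab}, $\osc w\le C\lambda\delta$. Together with \eqref{alt}, these imply
\begin{equation}\label{wbig}
(1-C\lambda)\delta\le w\le\delta .
\end{equation}

\medskip\noindent
\emph{Step 2. Comparison with the flow.} Let $\cL=\partial_t-\Delta_\varphi$ and $v=\rho-w+\lambda^2\delta t$. By \eqref{amgm},
\begin{equation}\label{Lv}
\cL v=\partial_t\varphi+\Delta_\varphi(\psi+w-\varphi)+\lambda^2\delta\ge\lambda(w-\bar\rho)+\lambda^2\delta\ge0 .
\end{equation}
So $a(t)=\min_Mv(\cdot,t)$ is nondecreasing. Moreover $a(L)-a(0)\le3\delta=3\lambda^2\delta L$. Hence at least $L/2$ of the integers $k\in[0,L)$ satisfy $a(k+1)-a(k)\le6\lambda^2\delta$.

For each such $k$, apply Theorem \ref{measure} to $(v-a(k))/(6\lambda^2\delta)$. We obtain a set $\Gamma_k\subset M\times[k,k+1]$ of measure at least $\kappa$ on which
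\[
v\le a(k)+C\lambda^2\delta,\qquad \cL v\le C\lambda^2\delta .
\]
By \eqref{wbig} and \eqref{Lv}, the second inequality gives $\Gamma_k\subset E\times[k,k+1]$, where
\[
E=\{\bar\rho\ge(1-C\lambda)\delta\}.
\]

Suppose now that $\min\rho_L<\lambda\delta$. Then $\min\rho_k<\lambda\delta$, so $a(k)\le\lambda\delta-\min w+\lambda^2\delta k$. The first inequality therefore gives, on $\Gamma_k$,
\[
\rho\le\lambda\delta+\osc w+C\lambda^2\delta\le C\lambda\delta\le\delta/2
\]
if $L$ is large. Summing over $k$,
\[
\frac L2\cdot\kappa\cdot\frac\delta2\le\int_0^L\!\!\int_E(\delta-\rho)\,\omega^n\,dt=L\int_E(\delta-\bar\rho)\,\omega^n\le CL\lambda\delta .
\]
This is false for a large uniform $L$, which we now fix.
\end{proof}

\section{Convergence of the flow}

We return to the degenerate data of Section 1. Adding a constant to $F$ changes $\varphi$ by a multiple of $t$, so we may assume that $b=0$. We also assume that $\sup\varphi_0=0$. Write $\alpha_j=\theta+j^{-1}\omega$, and let $\cH_j$ and $\MA_j$ be the corresponding objects. We pass to subsequences freely.

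\begin{lemma}\label{limit}
Let $u_j\in\cH_j$ be uniformly bounded, with $\MA_j(u_j)$ bounded in $L^p$. Suppose that $u_j$ converges in $L^1$ to a $\theta$-psh function $u$. Then $u\le u_j+o(1)$ uniformly on $M$, and $\MA_j(u_j)\,\omega^n\to\theta_u^n$ weakly.
\end{lemma}

\begin{proof}
For $k\ge j$ we have $u_k\in\cH_j$, so Lemma \ref{L1} gives $u_k\le u_j+C\|u_k-u_j\|_1^\gamma$. Letting $k\to\infty$ proves the first claim. The same inequality shows that any subsequence has a further subsequence which decreases to $u$ after we add constants tending to zero. The second claim then follows from the Bedford-Taylor convergence theorem.
\end{proof}

Let $F_j$ be smooth with $e^{F_j}\to e^F$ in $L^p$. Use (A) to solve
\[
\MA_j(\psi_j)=e^{F_j+b_j},\qquad \sup\psi_j=0 .
\]
By \eqref{mass} and the arithmetic-geometric mean inequality, $\int e^{(F_j+b_j)/n}\omega^n\le C$. So $b_j$ is bounded above. It is also bounded below: take $w$ from Lemma \ref{barrier} with $\MA_j(w)\ge ce^{F_j}$, and evaluate at a maximum point of $w-\psi_j$. Lemmas \ref{L1} and \ref{limit}, with the uniqueness of the constant in (B), now show that $b_j\to0$. Thus Sections 2--5 apply to $f=e^{F_j+b_j}$, with constants independent of $j$.

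Suppose that $\varphi_0$ is bounded. By Demailly's regularization \cite{De}, by (C), and by a diagonal argument, there are smooth solutions $\varphi^j$ of
\[
\partial_t\varphi^j=\log\MA_j(\varphi^j)-F_j,\qquad \varphi^j_0\in\cH_j,\quad \sup\varphi^j_0=0,
\]
such that
\begin{equation}\label{approx}
\varphi^j_t\to\varphi_t\quad\text{in }L^1(M)\text{ for every }t\ge T_1 .
\end{equation}
Theorem \ref{basic} applies to $\varphi^j-b_jt$. Its bounds do not depend on the initial data, so they pass to the solutions starting from $\max(\varphi_0,-k)$ and to their decreasing limit. A second diagonal argument therefore gives \eqref{approx} for arbitrary $\varphi_0$.

\begin{proof}[Proof of Theorem \ref{T1}]
For $s,s'\ge T_1$ and $t\ge0$, we have
\begin{gather}
|\varphi_s|\le C,\qquad \|\varphi_{s+t}-\varphi_s\|_\infty\le Ct/\sqrt s,\label{e1}\\
e^{F-C/\sqrt s}\,\omega^n\le\theta_{\varphi_s}^n\le e^{F+C/\sqrt s}\,\omega^n,\label{e2}\\
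\|\varphi_{s+t}-\varphi_{s'+t}\|_\infty\le C\|\varphi_s-\varphi_{s'}\|_1^\gamma .\label{e3}
\end{gather}
The first two lines follow from Theorem \ref{basic} and Lemma \ref{limit}. For the third, the maximum principle shows that the uniform distance between two time translates of $\varphi^j-b_jt$ is nonincreasing. We estimate the initial distance by Lemma \ref{L1} and let $j\to\infty$.

Choose $s_k\to\infty$ such that $\varphi_{s_k}$ converges in $L^1$ to a $\theta$-psh function $\varphi_\infty$. By \eqref{e1}, $\varphi_{s_k+t}\to\varphi_\infty$ in $L^1$ for each fixed $t$. Put $s=s_k$ and $s'=s_l$ in \eqref{e3}, and let $l\to\infty$. This gives
\[
\sup_{t\ge0}\|\varphi_{s_k+t}-\varphi_\infty\|_\infty\le C\|\varphi_{s_k}-\varphi_\infty\|_1^\gamma .
\]
So the whole flow converges uniformly. By \eqref{e2}, the limit solves \eqref{ell}.

Now suppose that $F$ and $\varphi_\infty$ are smooth near a closed coordinate ball $\overline B$. Then $\theta_{\varphi_\infty}>0$ there. Choose the $F_j$ so that $F_j=\log\MA_j(\varphi_\infty)$ on $B$. The function $\varphi_\infty$ is then a stationary solution on $B$ of each approximating flow.

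We use Wang's small perturbation theorem \cite[Theorem 1.1]{Wa}. It concerns equations $\partial_tu=\mathcal F(D^2u,x)$, where $\mathcal F$ is elliptic, $\mathcal F(0,x)=0$, and $\mathcal F$ is smooth and uniformly elliptic near the zero matrix. It provides $\mu>0$ such that any solution with $|u|\le\mu$ on a cylinder satisfies interior parabolic H\"older bounds on its second derivatives, with $D^2u$ in the region of uniform ellipticity. This applies to $u=\varphi^j-\varphi_\infty$, with constants independent of $j$.

Let $s$ be so large that $|\varphi_t-\varphi_\infty|\le\mu/2$ for $t\ge s$. For large $j$ we have $|\varphi^j-\varphi_\infty|\le\mu$ on $B\times[s,s+1]$. Here the upper bound comes from Hartogs' lemma and the lower bound from Lemma \ref{limit}, and both are uniform in $t$ by the Lipschitz bound in time. Wang's theorem and the Schauder estimates give interior bounds of every order, independent of $j$ and $s$. These bounds pass to $\varphi$. Interpolation with the uniform convergence gives convergence in $C^\infty_{\rm loc}(B)$.
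\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $H_j$ be the heat semigroup of the Riemannian metric of $\omega$ at time $1/j$, and take $e^{F_j}=H_j(e^F)$. In case (ii), Jensen's inequality gives $F_j\ge H_jh$, and $\|H_jh\|_{W^{1,1}}\le C\|h\|_{BV}$. So in both cases $F_j+b_j$ satisfies \eqref{hyp} uniformly in $j$. Theorem \ref{decay} and \eqref{approx} give the exponential estimate. Interpolation, as above, gives the exponential rate for the local smooth convergence.

For uniqueness, let $\psi$ and $\psi'$ be bounded solutions of \eqref{ell}. Choose uniformly bounded smooth functions $g_j\to\psi$ almost everywhere. For $0<\lambda\le1$, solve
\[
\log\MA_j(u_j)=F_j+b_j+\lambda(u_j-g_j).
\]
The maximum principle for $u_j-\psi_j$ gives $|u_j|\le C$, with $C$ independent of $j$ and $\lambda$. By Lemma \ref{limit}, any $L^1$ limit $u$ of the $u_j$ solves $\theta_u^n=e^{\lambda(u-\psi)}e^F\omega^n$. Hence $u=\psi$ by (B).

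Construct $u_j'\to\psi'$ in the same way. Theorem \ref{stab} gives $\osc(u_j-u_j')\le C\lambda$. Letting $j\to\infty$ and then $\lambda\to0$, we see that $\psi-\psi'$ is constant. In case (i) this argument uses only that the density is nonnegative, lies in $L^p$, and has positive integral.
\end{proof}

\section{The counterexample}

We prove Theorem \ref{T3} on $\mathbb P^3$. For $\mathbb P^3\times Y$, one takes a product metric and pulls back all functions; the same proof then applies.

Write the homogeneous coordinates as $(z',z'')\in\mathbb C^2\times\mathbb C^2$. Off the two lines $z'=0$ and $z''=0$, set
\[
r=\log\frac{|z'|^2}{|z''|^2},\qquad \sigma_0=\sqrt{-1}\partial r\wedge\bar\partial r,\qquad \sigma_1=dd^c\log|z'|^2,\qquad \sigma_2=dd^c\log|z''|^2 .
\]
These forms are semipositive of rank one, and $\sigma_0\wedge\sigma_1\wedge\sigma_2>0$. For a function $k(r)$,
\[
dd^ck=k''\sigma_0+k'(\sigma_1-\sigma_2).
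\]
With $x=e^r/(1+e^r)$, the Fubini-Study form is $x'\sigma_0+x\sigma_1+(1-x)\sigma_2$.

Let $y_0(r)=\eps_0e^{-1/(1-r^2)}$ for $|r|<1$, and $y_0=0$ otherwise. Define
\[
\Theta=A(r)\sigma_0+B(r)\sigma_1+D(r)\sigma_2
\]
as follows. For $|r|\le2$, let
\[
A=\frac12\Big(1-\frac{y_0^2}{(1-r^2)^2}\Big),\qquad B=(1-r)^2,\qquad D=(1+r)^2 .
\]
For $|r|\ge3$, let $\Theta$ be the Fubini-Study form. In between, take the coefficients to be smooth and positive. Fix $\eps_0>0$ so small that $A\ge\frac14$, $|y_0'|\le A/2$ and $y_0\le\frac12\min(B,D)$ on $[-1,1]$. Then $\Theta$ is a smooth semipositive form on $\mathbb P^3$, positive off $\{r=\pm1\}$.

Let $k_*(r)$ be $\eps_1r^2/2$ times a cutoff function that equals one on $[-2,2]$ and is supported in $[-3,3]$. Put
\[
\omega=\Theta+dd^ck_* .
\]
For $|r|\le2$ the coefficients of $\omega$ are $A+\eps_1$, $(1-r)^2+\eps_1r$ and $(1+r)^2-\eps_1r$. So $\omega$ is a Hermitian metric for small $\eps_1>0$. A function $u$ is $\Theta$-psh exactly when $u-k_*$ is $\omega$-psh, and we work with $\Theta$-psh functions from now on.

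Put $P(r,y)=(B+y)(D-y)$. If $y=k'$, then
\begin{equation}\label{radial}
(\Theta+dd^ck)^3=6\,(A+y')\,P(r,y)\;\sigma_0\wedge\sigma_1\wedge\sigma_2 .
\end{equation}
For $|r|\le2$ we have $P=(1-r^2)^2+4ry-y^2$.

\begin{proof}[Proof of Theorem \ref{T3} (a) and (b)]
On $|r|<1$ we have $y_0'=-2ry_0/(1-r^2)^2$. By the definition of $A$,
\[
(A+y_0')P(r,y_0)-(A-y_0')P(r,-y_0)=8rAy_0+2y_0'\big((1-r^2)^2-y_0^2\big)=0 .
\]
The left side also vanishes for $|r|\ge1$. Let $k_0(r)=\int_{-\infty}^ry_0$. This function is constant near each of the two lines, so it is smooth on $\mathbb P^3$. By the choice of $\eps_0$, both $k_0$ and $-k_0$ are $\Theta$-psh. By \eqref{radial},
\[
(\Theta+dd^ck_0)^3=(\Theta-dd^ck_0)^3=:e^F\omega^3 .
\]
The density $e^F$ is smooth and positive off $\{r=\pm1\}$. Near these hypersurfaces it is $(1-r^2)^2$ times a smooth positive function. The functions $k_0-k_*$ and $-k_0-k_*$ solve \eqref{ell} with $b=0$, and their difference is not constant.
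\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} (c)]
Let $\Phi=(A+y_0')P(r,y_0)$. For small $\eps>0$ we construct a solution $y_\eps$ on $(-1,\infty)$ of
\begin{equation}\label{ode}
y'=e^{-\eps}\,\Phi/P(r,y)-A,\qquad 0<y<D .
\end{equation}

\medskip\noindent
\emph{Step 1. Construction of $y_\eps$.} For $r\ge3$, define $y_\eps\in(0,1-x)$ by
\[
\int_{x+y_\eps}^1s(1-s)\,ds=e^{-\eps}\int_x^1s(1-s)\,ds .
\]
This solves \eqref{ode} and is increasing in $\eps$. Continue the solution backwards in $r$. By ODE comparison, the solutions remain ordered in $\eps$.

On compact subsets of $(1,3]$ the equation is regular, and $y=0$ solves it when $\eps=0$. So $y_\eps>0$ and $y_\eps=O(\eps)$ there. The derivative $Z=\partial_\eps y_\eps|_{\eps=0}$ solves a linear equation $Z'=-A+a(r)Z$ with $Z(3)>0$. Hence $Z(2)>0$, and $y_\eps(2)\ge c\eps$.

On $[1,2]$ we have $A=\frac12$ and $\Phi=ABD$. Since $y_\eps'\ge-\frac12$, we have $y_\eps\le1$ there for small $\eps$. Writing $s=r-1$, we obtain
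\begin{equation}\label{drop}
-y_\eps'\ge\frac{y_\eps(4r-y_\eps)}{2P}\ge\frac{y_\eps}{6(s^2+y_\eps)}\ge\frac1{12}\min\Big(1,\frac{y_\eps}{s^2}\Big).
\end{equation}
In particular $y_\eps(1)>0$, so the solution continues past $r=1$. On $(-1,1)$ it stays above $y_0$ by comparison. It stays below $D$ because $\Phi/P\to+\infty$ as $y\uparrow D$. Thus $y_\eps$ exists on $(-1,\infty)$, and $y_\eps\to0$ as $r\downarrow-1$.

Extend $y_\eps$ by zero for $r\le-1$. It is continuous, it is smooth off $r=-1$, and $y_\eps'\ge-A$. So it is locally absolutely continuous. The function $k_\eps=\int_{-\infty}^ry_\eps$ is therefore continuous and $\Theta$-psh on $\mathbb P^3$. It vanishes on $\{r\le-1\}$ and is nondecreasing in $\eps$. Formula \eqref{radial} extends to $k_\eps$ by mollification in $r$, and the lines carry no mass because $k_\eps$ is bounded. Hence
\begin{equation}\label{keps}
\Theta_{k_\eps}^3=e^{F}\omega^3\ \text{ on }\{r\le-1\},\qquad \Theta_{k_\eps}^3=e^{F-\eps}\omega^3\ \text{ on }\{r>-1\}.
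\end{equation}

\medskip\noindent
\emph{Step 2. Dependence on $\eps$.} Let $s_1\in(0,1)$ be the point where $y_\eps(1+s_1)=s_1^2$. Integrating \eqref{drop} over $[0,s_1]$ gives $s_1\le12\,y_\eps(1)$. Integrating it over $[s_1,1]$ gives $1/s_1-1\le12\log(1/y_\eps(2))$. Since $y_\eps(2)\ge c\eps$,
\begin{equation}\label{log}
y_\eps(1)\ge\frac{c}{\log(1/\eps)} .
\end{equation}
On the other hand, $y_\eps(1)\le y_\eps(r)+(r-1)/2$ for each $r\in(1,2]$. So $y_\eps(1)\to0$ as $\eps\to0$.

On $[\frac12,1]$ we have $y_\eps\le y_\eps(1)+\frac14\le2r$ for small $\eps$, and $P$ is increasing in $y$ for $y\le2r$. By \eqref{ode}, $y_\eps-y_{\eps'}$ is nonincreasing on $[\frac12,1]$ whenever $0<\eps'<\eps$. As this difference is nonnegative everywhere,
\begin{equation}\label{gain}
k_\eps(1)-k_{\eps'}(1)\ge\tfrac12\big(y_\eps(1)-y_{\eps'}(1)\big).
\end{equation}

\medskip\noindent
\emph{Step 3. The flow.} Fix a small $\eps_2>0$. Let $\varphi$ be the flow starting from $k_{\eps_2}-k_*$, and put $u_t=\varphi_t+k_*$. By \eqref{keps}, $k_{\eps_2}$ is a supersolution and $k_\eps-\eps t$ is a subsolution. By (C),
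\[
k_\eps-\eps t\le u_t\le k_{\eps_2}\qquad\text{for } 0<\eps\le\eps_2 .
\]
Theorem \ref{T1} gives a limit $u_\infty$ with $\Theta_{u_\infty}^3=e^F\omega^3$, and $u_\infty\le0$ on $\{r\le-1\}$. So for $0<\eps'<\eps_2$ the set $\{k_{\eps'}<u_\infty\}$ lies in $\{r>-1\}$. There $\Theta_{k_{\eps'}}^3=e^{-\eps'}\Theta_{u_\infty}^3$. By (B), $u_\infty\le k_{\eps'}$ everywhere.

Combine these inequalities with \eqref{gain}, and let $\eps'\to0$. By \eqref{log}, on $\{r=1\}$ we have
\[
\varphi_t-\varphi_\infty\ge\tfrac12y_\eps(1)-\eps t\ge\frac{c}{\log(1/\eps)}-\eps t .
\]
Taking $\eps=t^{-2}$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Bl} Z. B{\l}ocki, \emph{On the uniform estimate in the Calabi-Yau theorem, II}, Sci. China Math. 54 (2011).

\bibitem{Bu} N. Buchdahl, \emph{On compact K\"ahler surfaces}, Ann. Inst. Fourier 49 (1999).

\bibitem{Cao} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).

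\bibitem{Ch} P. Cherrier, \emph{\'Equations de Monge-Amp\`ere sur les vari\'et\'es hermitiennes compactes}, Bull. Sci. Math. 111 (1987).

\bibitem{Chi} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016).

\bibitem{Da} Q.-T. Dang, \emph{Pluripotential Chern-Ricci flows}, Indiana Univ. Math. J. 73 (2024); arXiv:2201.01150.

\bibitem{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem{DL} E. Di Nezza and C. H. Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler-Ricci flow}, Adv. Math. 305 (2017).

\bibitem{DK} S. Dinew and S. Ko{\l}odziej, \emph{Pluripotential estimates on compact Hermitian manifolds}, arXiv:0910.3937.

\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Weak solutions to degenerate complex Monge-Amp\`ere flows II}, Adv. Math. 293 (2016).

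\bibitem{Ga} P. Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977).

\bibitem{Gi} M. Gill, \emph{Convergence of the parabolic complex Monge-Amp\`ere equation on compact Hermitian manifolds}, Comm. Anal. Geom. 19 (2011).

\bibitem{GL} V. Guedj and C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 3: Solving Monge-Amp\`ere equations on hermitian manifolds}, J. Reine Angew. Math. 800 (2023); arXiv:2107.01938.

\bibitem{GLZ} V. Guedj, C. H. Lu and A. Zeriahi, \emph{Pluripotential K\"ahler-Ricci flows}, Geom. Topol. 24 (2020).

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm, \emph{Diameter estimates in K\"ahler geometry}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Han} J. Han, \emph{Parabolic Monge-Amp\`ere equations on a family of Calabi-Yau manifolds}, arXiv:2610.01202.

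\bibitem{Ko} S. Ko{\l}odziej, \emph{Some sufficient conditions for solvability of the Dirichlet problem for the complex Monge-Amp\`ere operator}, Ann. Polon. Math. 65 (1996).

\bibitem{KN1} S. Ko{\l}odziej and N. C. Nguyen, \emph{Weak solutions to the complex Monge-Amp\`ere equation on Hermitian manifolds}, Contemp. Math. 644 (2015).

\bibitem{KN2} S. Ko{\l}odziej and N. C. Nguyen, \emph{Stability and regularity of solutions of the Monge-Amp\`ere equation on Hermitian manifolds}, Adv. Math. 346 (2019).

\bibitem{LP} C. H. Lu and T.-T. Phung, \emph{On uniqueness of solutions to complex Monge-Amp\`ere mean field equations}, arXiv:2501.18281.

\bibitem{LPT} C. H. Lu, T.-T. Phung and T. D. T\^o, \emph{Stability and H\"older regularity of solutions to complex Monge-Amp\`ere equations on compact Hermitian manifolds}, Ann. Inst. Fourier 71 (2021).

\bibitem{OS} D. Ornstein and L. Sucheston, \emph{An operator theorem on $L_1$ convergence to zero with applications to Markov kernels}, Ann. Math. Statist. 41 (1970).

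\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).

\bibitem{To} T. D. T\^o, \emph{Regularizing properties of complex Monge-Amp\`ere flows II: Hermitian manifolds}, arXiv:1701.04023.

\bibitem{TW} V. Tosatti and B. Weinkove, \emph{The complex Monge-Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010).

\bibitem{Ts} K. Tso, \emph{On an Aleksandrov-Bakel'man type maximum principle for second-order parabolic equations}, Comm. Partial Differential Equations 10 (1985).

\bibitem{Wa} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013); arXiv:1111.5888.

\end{thebibliography}

\end{document}
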